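\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Kc}{\mathcal K}
\newcommand{\fka}{\mathfrak a}
\newcommand{\T}{\mathrm T}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\height}{height}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Problem}[Theorem]{Problem}
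\newtheorem{Question}[Theorem]{Question}

\title[Bourbaki ideals and Murphy's law]{Bourbaki ideals and Murphy's law for smooth subvarieties of small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a graded Bourbaki ideal of large degree has, up to smooth parameters, the same deformation space as the sheaf from which it is obtained, and we prove analogues for determinantal and Pfaffian ideals. It follows that every singularity of finite type over $\ZZ$ occurs on the Hilbert scheme of smooth surfaces in $\PP^4$, of smooth threefolds in $\PP^5$, of smooth sixfolds in $\PP^9$, and of smooth $k$-folds in $\PP^{2k-1}$ for all $k\ge3$. In dimensions $2$ to $6$ we reach every case of codimension at least two left open by Hartshorne's conjecture on complete intersections, except fourfolds in $\PP^6$. Every such singularity also occurs on the moduli of stable vector bundles of rank $n$ on $\PP^n$, for each $n\ge4$.
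\end{abstract}

\maketitle

\section{Introduction}\label{section1}

This paper is about the deformations of Bourbaki ideals, and about what they imply for the classification of smooth projective varieties of small codimension. Let $S=K[x_0,\dots,x_n]$ be a polynomial ring over an algebraically closed field, and let $M$ be a finitely generated graded torsionfree $S$-module of rank $r>1$. For every large $t$ there is a {\it graded Bourbaki sequence}
\begin{equation}\label{bourbaki}
0\to S(-t)^{r-1}\to M\to I(b)\to 0,
\end{equation}
where $I$ is a graded ideal with $\height(I)\ge2$; see Herzog, Kumashiro and Stamate \cite[Theorem 2.1]{HKS}. Such sequences are useful because they pass information from $M$ to $I$. They are also the standard way to construct subvarieties of codimension two. We will see that they pass on the whole deformation theory.

Following Vakil \cite{V}, consider the equivalence relation on pointed schemes generated by $(U,u)\sim(V,v)$ whenever there is a smooth morphism $U\to V$ sending $u$ to $v$. Its classes are called {\it singularity types}. A moduli space satisfies {\it Murphy's law} if every singularity type of finite type over $\ZZ$ occurs on it.

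\begin{Problem}\label{problem}
For which pairs $(k,n)$ does the Hilbert scheme of smooth connected $k$-dimensional subvarieties of $\PP^n$ satisfy Murphy's law?
\end{Problem}

Vakil proved the law for smooth surfaces in $\PP^5$, for surfaces in $\PP^4$ if singular ones are allowed, and for abstract smooth varieties of any dimension $k\geq2$ \cite[Theorem 1.1]{V}. For Hilbert schemes of points see \cite{Er,J}. Since every smooth projective $k$-fold embeds in $\PP^{2k+1}$, the real content of Problem~\ref{problem} lies in the range $n\le 2k$, where smoothness is a strong restriction.

In that range there are also reasons to expect good behavior. Complete intersections are unobstructed. So are arithmetically Cohen--Macaulay subschemes of codimension two \cite{El} and arithmetically Gorenstein subschemes of codimension three \cite{KMR}. Moreover, Hartshorne \cite{Ha} conjectured that a smooth complex $k$-fold in $\PP^n$ is a complete intersection if $3k>2n$. In the other direction, Mohan Kumar, Peterson and Rao \cite{MPR} found a component of the Hilbert scheme of smooth surfaces in $\PP^4$ which exists only in characteristic $2$. Our main result is the following.

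\begin{Theorem}\label{main}
Let $2\le k\le n-2$, and assume that one of the following conditions holds:
\begin{enumerate}[{\rm (i)}]
\item $n\ge 2k-1$;
\item $k\le6$ and $n\ge k+3$.
\end{enumerate}
Then the Hilbert scheme of smooth connected $k$-dimensional subvarieties of $\PP^n$ satisfies Murphy's law. Each singularity type is attained at a variety $X$ with $H^1(X,T_{\PP^n}|_X)=0$, so that the Hilbert scheme at $X$ is also versal for the deformations of the abstract variety $X$.
\end{Theorem}

In low dimensions the theorem applies as follows.
\[
\begin{array}{c|ccccc}
k&2&3&4&5&6\\ \hline
\text{Murphy's law holds for }n\ge&4&5&7&8&9
\end{array}
\]
Every smaller value of $n$ corresponds to hypersurfaces or satisfies $3k>2n$, with the single exception of $(k,n)=(4,6)$. There all known smooth complex examples are complete intersections. Thus, apart from that case, the table is best possible if Hartshorne's conjecture is true. The pair $(6,9)$ lies exactly on the boundary $3k=2n$.

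As a consequence, in all cases of Theorem~\ref{main} there are smooth subvarieties in every characteristic $p$ which lift modulo any prescribed power of $p$ and no further, and the Hilbert scheme has components of every multiplicity (Corollary~\ref{consequences}). We do not treat curves, nor the pairs with $k\ge7$ and $3k/2\le n\le 2k-2$.

The link with Bourbaki sequences is part (a) of the next theorem.

\begin{Theorem}\label{second}
\begin{enumerate}[{\rm (a)}]
\item Let $n\ge3$ and $t\ge\reg M+3$. For every sequence \eqref{bourbaki} with $\height(I)\ge2$, the Hilbert scheme at the subscheme defined by $I$ has the same singularity type as the moduli stack of coherent sheaves on $\PP^n$ at $\widetilde M$.
\item For every $n\ge4$, the moduli stack of slope stable vector bundles of rank $n$ on $\PP^n$ satisfies Murphy's law.
\end{enumerate}
\end{Theorem}

The stable sheaves in \cite{V} are torsionfree of rank one, and are not locally free.

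Several ingredients have a history. Deformations of a subscheme of codimension two were compared with those of an associated module or sheaf by Martin-Deschamps and Perrin \cite{MP} and by Kleppe \cite{Kp}. Deformations of a bundle were compared with those of its syzygy bundle by Fantechi and Mir\'o-Roig \cite{FM}. The principle that a construction of very large degree preserves the singularity type appears, for hypersurface sections, in the work of Fantechi and Pardini \cite{FP}. The smooth determinantal and Pfaffian varieties attached to a vector bundle are classical \cite{Kl,O,W}. What we add is a chain of comparisons, valid over $\ZZ$, which leads from an arbitrary coherent sheaf on $\PP^n$ to a smooth subvariety of the same $\PP^n$. Vakil's theorem on singular surfaces in $\PP^4$ is then the only universality result that we need.

The paper is arranged as follows. Section~\ref{section2} collects facts on lifting. In Section~\ref{section3} we prove Theorem~\ref{second}(a), and we replace an arbitrary sheaf by a vector bundle without changing the singularity type. Sections~\ref{section4} and~\ref{section5} pass from a vector bundle to a smooth determinantal or Pfaffian subvariety. In Section~\ref{section6} these steps are put together.

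We use the following notation. $K$ is an algebraically closed field of any characteristic. $\Hilb^n$ is the Hilbert scheme of $\PP^n_\ZZ$, and $\Coh^n$ is the stack of flat families of coherent sheaves on $\PP^n_\ZZ$. The latter is algebraic and locally of finite type over $\ZZ$; see \cite[Th\'eor\`eme 4.6.2.1]{LM}. Sheaves and subschemes are defined over $K$ unless another base is indicated. We write $(-)^*$ for the dual and $(-)^\T$ for the transpose.

\section{Preliminaries}\label{section2}

The singularity type of an algebraic stack at a point is that of a smooth atlas at any point above it. It does not depend on the choices, and it is preserved by morphisms which are smooth at the point. For a coherent sheaf $\Fc$ on $\PP^n_K$ and a closed subscheme $X\subseteq\PP^n_K$, we denote by $\sigma(\Fc)$ and $\sigma(X)$ the singularity types of $\Coh^n$ at $\Fc$ and of $\Hilb^n$ at $X$.

We check smoothness at a $K$-point by the infinitesimal criterion. Throughout, $A'\to A$ is a surjection of Artinian local rings with residue field $K$, whose kernel $\fka$ is annihilated by the maximal ideal. These rings need not contain a field. An object over $K$ is written $\Fc$, a flat deformation of it over $A$ is written $\Fc_A$, and a flat lift of $\Fc_A$ to $A'$ is written $\Fc'$. For coherent sheaves, flatness gives an exact sequence
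\begin{equation}\label{small}
0\to\fka\otimes_K\Fc\to\Fc'\to\Fc_A\to0.
\end{equation}
A homomorphism of flat sheaves which is surjective over $K$ is surjective with flat kernel. If it is injective over $K$, then it is injective with flat cokernel.

In the next two lemmas $P$ is a projective space or a product of two projective spaces.

\begin{Lemma}\label{ext}
Let $\Fc'$ and $\Gc'$ be coherent sheaves on $P_{A'}$, flat over $A'$. If $\Ext^{i+1}(\Fc,\Gc)=0$, then the map $\Ext^i(\Fc',\Gc')\to\Ext^i(\Fc_A,\Gc_A)$ is surjective.
\end{Lemma}

\begin{proof}
Apply $\Ext^\bullet(\Fc',-)$ to the sequence \eqref{small} for $\Gc'$. Since $\Fc'$ is flat, we have $\Ext^i(\Fc',\Gc_A)=\Ext^i_{P_A}(\Fc_A,\Gc_A)$ and $\Ext^{i+1}(\Fc',\fka\otimes\Gc)=\fka\otimes\Ext^{i+1}_{P_K}(\Fc,\Gc)=0$.
\end{proof}

We shall also lift vector bundles with extra structure. An isomorphism of two lifts is always required to be the identity over $A$.

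\begin{Lemma}\label{glue}
Consider lifts to $P_{A'}$ of a system of vector bundles and homomorphisms on $P_A$, subject to a local condition. Suppose that lifts exist locally, that any two are locally isomorphic, and that their sheaves of automorphisms are canonically identified with $\fka\otimes\Kc$, for a coherent sheaf $\Kc$ on $P_K$. If $H^2(\Kc)=0$, then a global lift exists.
\end{Lemma}

\begin{proof}
Choose lifts on the members of an affine open cover. On a double intersection, the isomorphisms between the two lifts form a torsor under $\fka\otimes\Kc$. It has a section because the intersection is affine. The failure of these isomorphisms to be compatible on triple intersections is a \v Cech $2$-cocycle with values in $\fka\otimes\Kc$. This cocycle is a coboundary, so the isomorphisms can be corrected and the lifts glue.
\end{proof}

The following form of Bertini's theorem holds in every characteristic; cf.\ \cite{Kl}.

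\begin{Lemma}\label{bertini}
Let $W$ be a vector bundle on $\PP^n_K$ such that $W(-1)$ is globally generated. Let $\Sigma$ be a locally closed subscheme of the total space of $W$, smooth over $\PP^n_K$ and of pure codimension $c$. For a general section $s$ of $W$, the scheme $s^{-1}(\Sigma)$ is empty or smooth of codimension $c$. It is empty if $c>n$.
\end{Lemma}

\begin{proof}
Global sections of $W$ surject onto the $1$-jets at each point $x$. The condition $s(x)\in\Sigma$ has codimension $c$. If $c\le n$, failure of transversality at $x$ means in addition that a $c\times n$ matrix has rank less than $c$, a condition of codimension $n-c+1$. In both cases the sections which are bad at $x$ have codimension greater than $n$. Now let $x$ vary.
\end{proof}

\begin{Lemma}\label{embed}
Let $X\subseteq\PP^n_K$ be a closed subscheme.
\begin{enumerate}[{\rm (a)}]
\item If $H^1(\Oc_X(1))=0$, then $\sigma(X)$ does not change under a linear embedding $\PP^n\subseteq\PP^N$. If also $H^1(T_{\PP^n}|_X)=0$, then $H^1(T_{\PP^N}|_X)=0$.
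\item If $H^1(T_{\PP^n}|_X)=0$ and $X_A\subseteq\PP^n_A$ is a deformation of $X$, then every abstract flat lift $X'$ of $X_A$ embeds in $\PP^n_{A'}$, extending the given embedding.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Projection onto the first $n+1$ coordinates defines a morphism to $\Hilb^n$ on an open neighborhood of $X$ in $\Hilb^N$. A point of this neighborhood is a subscheme of $\PP^n$ together with $N-n$ sections of its sheaf $\Oc(1)$. These sections lift by Lemma~\ref{ext}, so the morphism is smooth at $X$. The second assertion holds because $T_{\PP^N}|_X$ is an extension of $\Oc_X(1)^{N-n}$ by $T_{\PP^n}|_X$.

(b) The obstruction to extending the morphism $X_A\to\PP^n$ to $X'$ lies in $\fka\otimes H^1(T_{\PP^n}|_X)$. An extension is a closed immersion by Nakayama's lemma.
\end{proof}

Two cohomological facts will be used without further comment. First, if $G$ is a vector bundle on $\PP^n_K$, then $H^i(G(-t))=0$ for $i<n$ and $t\gg0$. Second, if $\cdots\to\Fc_1\to\Fc_0\to\Fc\to0$ is a finite resolution and $H^{i+j}(\Fc_j)=0$ for all $j$, then $H^i(\Fc)=0$.

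\section{Deformations of Bourbaki sequences}\label{section3}

In this section $n\ge3$. We begin with a well-known fact, whose proof we include.

\begin{Lemma}\label{ideal}
If $X\subset\PP^n_K$ has codimension at least two, then $\sigma(X)=\sigma(\Ic_X)$.
\end{Lemma}

\begin{proof}
We show that the morphism $\Hilb^n\to\Coh^n$ which takes the ideal sheaf is smooth at $X$. Let $\Ic'$ be a flat lift of $\Ic_{X_A}$, and set $U=\PP^n\setminus X$. The sheaf $\Ic'$ is flat and has finite projective dimension on the closed fiber. Hence it locally has a finite free resolution, and it has a determinant line bundle \cite{KM}. This line bundle agrees with $\Ic'$ on $U$. It is trivial on $\PP^n_K$, hence on $\PP^n_{A'}$, because $H^1(\Oc)=0$. Thus $\Ic'|_U$ is trivial.

Since $X$ has codimension at least two, regular functions extend uniquely across $X$, over $A'$ and over $A$. Therefore a trivialization of $\Ic'|_U$ extends to a homomorphism $\iota'\colon\Ic'\to\Oc$. Its reduction differs from the inclusion $\Ic_{X_A}\to\Oc$ by a unit of $A$, and we rescale $\iota'$ so that they agree. Then $\iota'$ is injective with flat cokernel, and it defines the required lift of $X_A$.
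\end{proof}

The next proposition says that both operations needed below preserve the singularity type.

\begin{Proposition}\label{operations}
Let $\Fc$ be a coherent sheaf on $\PP^n_K$ and let $t\ge\reg\Fc+3$. Suppose that $\Gc$ fits into one of the exact sequences
\begin{enumerate}[{\rm (a)}]
\item $0\to\Oc(-t)^m\to\Fc\to\Gc\to0$;
\item $0\to\Gc\to\Oc(-t)^m\to\Fc\to0$.
\end{enumerate}
Then $\sigma(\Gc)=\sigma(\Fc)$.
\end{Proposition}

\begin{proof}
By the choice of $t$ and Serre duality,
\[
H^1(\Fc(t))=0\quad\text{and}\quad \Ext^2(\Fc,\Oc(-t))\cong H^{n-2}(\Fc(t-n-1))^*=0.
\]
For the second equality we used $n\ge3$. In each case consider the stack of exact sequences of the given shape with flat terms. It is open in the stack of pairs consisting of a flat sheaf and a homomorphism to it from $\Oc(-t)^m$, so it is algebraic and locally of finite type. It has two morphisms to $\Coh^n$, given by the terms $\Fc$ and $\Gc$. We show that both are smooth at our sequence.

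Given a lift $\Fc'$, the map $\Oc(-t)^m\to\Fc_A$ lifts by Lemma~\ref{ext}, since $H^1(\Fc(t))=0$. So the first morphism is smooth.

Now let a lift $\Gc'$ be given. Since $H^1(\Oc)=0$, the long exact sequences of $\Ext$ give injections
\begin{align*}
\Ext^2(\Gc,\Oc(-t))&\hookrightarrow\Ext^2(\Fc,\Oc(-t))=0&&\text{in case (a)},\\
\Ext^1(\Gc,\Oc(-t))&\hookrightarrow\Ext^2(\Fc,\Oc(-t))=0&&\text{in case (b)}.
\end{align*}
By Lemma~\ref{ext}, in case (a) the extension class in $\Ext^1(\Gc_A,\Oc(-t)^m)$ lifts, and the middle term of the lifted extension is flat. In case (b) the map $\Gc_A\to\Oc(-t)^m$ lifts, and the lift is injective with flat cokernel. So the second morphism is smooth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{second}{\rm (a)}]
Let $X$ be the subscheme defined by $I$. Sheafify \eqref{bourbaki}. Since $\reg\widetilde M\le\reg M$, Proposition~\ref{operations}(a) and Lemma~\ref{ideal} give $\sigma(\widetilde M)=\sigma(\Ic_X(b))=\sigma(\Ic_X)=\sigma(X)$.
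\end{proof}

\begin{Example}
Let $Z_i$, $2\le i\le n$, be the modules of Koszul cycles studied in \cite{HKS}. Then $\reg Z_i=i$ and $\widetilde Z_i=\Omega^{i-1}$. This bundle is exceptional, so it is unobstructed. Hence every Bourbaki ideal of $Z_i$ arising from \eqref{bourbaki} with $t\ge i+3$ and $\height(I)\ge2$ defines a smooth point of the Hilbert scheme.
\end{Example}

\begin{Corollary}\label{bundles}
Let $\Fc$ be a coherent sheaf on $\PP^n_K$. For every sufficiently large $r$ there is a vector bundle $E$ of rank $r$ on $\PP^n_K$ with $\sigma(E)=\sigma(\Fc)$.
\end{Corollary}

\begin{proof}
Apply Proposition~\ref{operations}(b) $n$ times, with a suitable $t$ at each step. The $n$th syzygy sheaf is locally free. In the last step $m$ may be any sufficiently large integer, since redundant generators are allowed.
\end{proof}

We can also lower the rank, by stopping the Bourbaki construction while the quotient is still locally free. The stability argument is the usual one with exterior powers, as in \cite{Ho}.

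\begin{Proposition}\label{stable}
For every coherent sheaf $\Fc$ on $\PP^n_K$ there is a slope stable vector bundle $G$ of rank $n$ with $\sigma(G)=\sigma(\Fc)$.
\end{Proposition}

\begin{proof}
Take $E$ as in Corollary~\ref{bundles} with $r>n$, and set $m=r-n$. Matrices of size $r\times m$ and rank less than $m$ have codimension $n+1$. By Lemma~\ref{bertini}, for $t\gg0$ there is therefore an exact sequence
\[
0\to\Oc(-t)^m\to E\to G\to0
\]
with $G$ locally free of rank $n$. Proposition~\ref{operations}(a) gives $\sigma(G)=\sigma(E)$.

Choose $C>0$, depending only on $E$, such that $H^i((\bigwedge^jE)(-\ell))=0$ for all $i<n$, all $j$ and all $\ell\ge C$. Let $0<a<n$. The bundle $\bigwedge^aG$ has a Koszul resolution of length $a$ whose $i$th term is a direct sum of copies of $(\bigwedge^{a-i}E)(-it)$. Hence $H^0((\bigwedge^aG)(-\ell))=0$ for $\ell\ge C$. A subsheaf of $G$ of rank $a$ and degree $\ell$ yields a nonzero section of $(\bigwedge^aG)(-\ell)$, so its slope is less than $C$. The slope of $G$ is $(c_1(E)+mt)/n$, which exceeds $C$ for $t\gg0$.
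\end{proof}

\section{Smooth determinantal subvarieties}\label{section4}

In this section $2\le k\le n-2$ and $n\ge2k-1$. We set $c=n-k$, fix a vector bundle $E$ of rank $r\ge c+2$ on $\PP^n_K$, and put $m=r-c+1\ge3$. For a homomorphism
\[
\varphi\colon\Oc(-t)^m\to E
\]
let $X(\varphi)$ be the subscheme defined by the $m$-minors of $\varphi$. When $c=2$, it is defined by a Bourbaki ideal.

We realize $X(\varphi)$ as the zero scheme of a section. Set
\[
P=\PP^n\times\PP^{m-1}\quad\text{and}\quad V=E(t)\boxtimes\Oc(1),
\]
so that $\dim P=r+k$. Then $\varphi$ is the same as a section of $V$. Let $Z(\varphi)\subseteq P$ be its zero scheme.

Suppose that $\varphi$ has rank at least $m-1$ at every point. Locally $\varphi$ is then the direct sum of an identity matrix of size $m-1$ and a column $(f_1,\dots,f_c)^\T$. Thus $X(\varphi)$ is defined by $f_1,\dots,f_c$, and the projection $Z(\varphi)\to X(\varphi)$ is an isomorphism. This holds over any base. If the fibers of $X(\varphi)$ have codimension $c$, the $f_i$ form a regular sequence on the fibers, and $X(\varphi)$ is flat over the base.

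\begin{Lemma}\label{generators}
Let $Z'\subseteq P_{A'}$ be flat over $A'$, and let $q_A\colon W_A\to\Ic_{Z_A}$ be a surjection from a vector bundle on $P_A$. Let $\mathcal B$ be the kernel of its reduction $q\colon W\to\Ic_Z$. If $H^2(W^*\otimes\mathcal B)=0$, then $(W_A,q_A)$ lifts to a vector bundle $W'$ with a surjection $W'\to\Ic_{Z'}$.
\end{Lemma}

\begin{proof}
Lifts exist locally, since generators of $\Ic_{Z_A}$ lift to generators of $\Ic_{Z'}$. Given two lifts, identify the bundles locally. The two maps then differ by a homomorphism $W\to\fka\otimes\Ic_Z$. As $q$ is surjective, this difference is locally of the form $q\circ a$ with $a\in\fka\otimes\mathcal{E}nd(W)$. Hence $1+a$ is an isomorphism between the lifts. The automorphisms of a lift are the maps $1+a$ with $q\circ a=0$, and they form the sheaf $\fka\otimes W^*\otimes\mathcal B$. Now apply Lemma~\ref{glue}.
\end{proof}

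\begin{Lemma}\label{vanishing}
Let $t\gg0$ and $1\le j\le r$. Then:
\begin{enumerate}[{\rm (a)}]
\item $H^i(\bigwedge^jV^*\otimes(G\boxtimes\Oc))=0$ for $i<r+k$ and $G\in\{\Oc,\Oc(1),T_{\PP^n}\}$;
\item $H^i(V\otimes\bigwedge^jV^*)=0$ for $i<r+k$, provided that $j\ge2$;
\item $H^{j+1}(\bigwedge^jV^*\otimes(\Oc\boxtimes T_{\PP^{m-1}}))=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Each of these bundles is an external tensor product. Its first factor is a bundle independent of $t$,twisted by a negative multiple of $t$, so it has cohomology only in degree $n$. In (a) and (b) the second factor is $\Oc(-j)$ or $\Oc(1-j)$, which has cohomology only in degree $m-1$. The K\"unneth formula proves these two parts.

For (c) we need $H^i(T_{\PP^{m-1}}(-j))=0$ for $i=j+1-n$. Here $i\le r+1-n=m-k\le m-2$. By the Euler sequence, for $j\ge1$ and $i\le m-2$ this group is nonzero only if $(i,j)=(0,1)$ or $(i,j)=(m-2,m)$. These cases would force $n=2$ or $n=3$, whereas $n\ge4$.
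\end{proof}

\begin{Theorem}\label{determinantal}
Let $t\gg0$, let $\varphi$ be general, and set $X=X(\varphi)$. Then:
\begin{enumerate}[{\rm (a)}]
\item $X$ is smooth and connected of dimension $k$;
\item $H^1(\Oc_X(1))=H^1(T_{\PP^n}|_X)=0$;
\item $\sigma(X)=\sigma(E)$.
\end{enumerate}
\end{Theorem}

\begin{proof}
(a) Among $r\times m$ matrices, those of rank $m-1$ have codimension $c$, and those of smaller rank have codimension $2(c+1)$. The hypothesis $n\ge2k-1$ says that $2(c+1)>n$. By Lemma~\ref{bertini}, $\varphi$ has rank at least $m-1$ everywhere, and $X$ is empty or smooth of dimension $k$. Hence $Z=Z(\varphi)\cong X$ is empty or of codimension $r$ in $P$, and the Koszul complex
\begin{equation}\label{koszul}
0\to\textstyle\bigwedge^rV^*\to\cdots\to\bigwedge^2V^*\to V^*\to\Oc_P\to\Oc_Z\to0
\end{equation}
is exact. Lemma~\ref{vanishing}(a) gives $H^0(\Ic_Z)=H^1(\Ic_Z)=0$. Therefore $H^0(\Oc_X)=K$, so $X$ is nonempty and connected.

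(b) Tensor \eqref{koszul} with $G\boxtimes\Oc$, where $G=\Oc(1)$ or $T_{\PP^n}$. We have $H^1(G\boxtimes\Oc)=0$. Lemma~\ref{vanishing}(a) applies to the other terms, because $j+1\le r+1<r+k$.

(c) Consider the stack of pairs $(E,\varphi)$ such that $\varphi$ has rank at least $m-1$ everywhere and the fibers of $X(\varphi)$ have codimension $c$. It maps to $\Coh^n$ by $E$ and to $\Hilb^n$ by $X(\varphi)$. The first morphism is smooth at our pair, since $H^1(E(t))=0$. It remains to show that the second one is smooth.

Let $(E_A,\varphi_A)$ be a deformation of the pair, and let $X'$ be a flat lift of $X_A=X(\varphi_A)$. The subscheme $Z_A=Z(\varphi_A)$ is the graph of a morphism $g_A\colon X_A\to\PP^{m-1}$. Tensoring \eqref{koszul} with $\Oc\boxtimes T_{\PP^{m-1}}$ and using Lemma~\ref{vanishing}(c), we obtain
\[
H^1(X,g^*T_{\PP^{m-1}})=0.
\]
Thus $g_A$ extends to $X'$. The graph $Z'\subseteq P_{A'}$ of the extension is a flat lift of $Z_A$.

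The kernel $\mathcal B$ of $V^*\to\Ic_Z$ is resolved by the terms $\bigwedge^jV^*$ of \eqref{koszul} with $j\ge2$. By Lemma~\ref{vanishing}(b), $H^j(V\otimes\bigwedge^jV^*)=0$ for these $j$. Hence $H^2(V\otimes\mathcal B)=0$. By Lemma~\ref{generators}, $V_A$ and its section lift to a vector bundle $V'$ on $P_{A'}$ with a section whose zero scheme is $Z'$.

The bundle $V'\otimes(\Oc\boxtimes\Oc(-1))$ is trivial on the fibers of the projection $P\to\PP^n$, and $H^1(\PP^{m-1},\Oc)=0$. By cohomology and base change, it is the pullback of its direct image, which is locally free and commutes with base change. Therefore $V'=E'(t)\boxtimes\Oc(1)$ for a lift $E'$ of $E_A$. The section corresponds to a lift $\varphi'$ of $\varphi_A$ with $Z(\varphi')=Z'$. Projecting to $\PP^n$ gives $X(\varphi')=X'$, as required.
\end{proof}

\section{Smooth Pfaffian subvarieties}\label{section5}

In codimension three, Theorem~\ref{determinantal} stops at $n=7$. With Pfaffians we can go up to $n=9$.

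In this section $5\le n\le9$, and $E$ is a vector bundle of odd rank $2u+1\ge5$ on $\PP^n_K$. Let $L=\Oc(t)$ and $N=\det E\otimes L^u$. A section $\phi$ of $\bigwedge^2E\otimes L$ is an alternating map $E^*\otimes L^{-1}\to E$. Write $\phi^{[j]}\in\bigwedge^{2j}E\otimes L^j$ for its divided powers. The submaximal Pfaffians of $\phi$ are the entries of
\[
\pi\colon E\to N,\qquad \pi(v)=\phi^{[u]}\wedge v.
\]
Let $X(\phi)$ be the subscheme which they define.

Suppose that $\phi$ has rank at least $2u-2$ at every point. Over any base, there are then local frames in which
\begin{equation}\label{normalform}
\phi=\begin{pmatrix}[x]&0\\0&J\end{pmatrix},\qquad
[x]=\begin{pmatrix}0&x_3&-x_2\\-x_3&0&x_1\\x_2&-x_1&0\end{pmatrix}.
\end{equation}
Here $x=(x_1,x_2,x_3)^\T$ is a column of local functions, and $J$ is the standard alternating matrix of size $2u-2$, with $J^2=-1$. In these frames $\pi=(x^\T,0)$, so $X(\phi)$ is defined by $x_1,x_2,x_3$. If its fibers have codimension three, then it is flat over the base, and the complex of Buchsbaum and Eisenbud \cite{BE}
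\begin{equation}\label{BE}
0\to N^{-1}\otimes L^{-1}\xrightarrow{\pi^\T}E^*\otimes L^{-1}\xrightarrow{\phi}E\xrightarrow{\pi}N\to N\otimes\Oc_{X(\phi)}\to0
\end{equation}
is exact. Indeed, it is locally the direct sum of the Koszul complex on $x$ and a trivial complex.

The infinitesimal automorphisms of the triple $(E,L,\phi)$ form the sheaf
\[
\Kc=\{(a,\lambda)\in\mathcal{E}nd(E)\oplus\Oc\mid a\phi+\phi a^\T=\lambda\phi\}.
\]
We allow automorphisms of $L$ so that the argument also works in characteristic $2$.

\begin{Lemma}\label{stabilizer}
Let $t\gg0$. If $\phi$ has rank at least $2u-2$ everywhere and $X(\phi)$ has codimension three, then $H^2(\Kc)=0$.
\end{Lemma}

\begin{proof}
Let $(a,\lambda)$ be a local section of $\Kc$. Multiplying its equation by $\pi^\T$ on the right gives $\phi a^\T\pi^\T=0$. By \eqref{BE}, there is a unique function $\mu$ with $\pi a=\mu\pi$. The resulting homomorphism $\mu\colon\Kc\to\Oc$ sends the global section $(1,2)$ to $1$. Hence $\Kc=\Oc\oplus\Kc_0$ with $\Kc_0=\Ker\mu$.

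If $\pi a=0$, then by \eqref{BE} we may locally write $a=\phi b$ with $b\colon E\to E^*\otimes L^{-1}$. In that case $a\phi+\phi a^\T=\phi(b-b^\T)\phi$. Set
\begin{align*}
\mathcal S&=\{(b,\lambda)\mid \phi(b-b^\T)\phi=\lambda\phi\},\\
\mathcal T&=\{(\gamma,\lambda)\mid \gamma\colon E\to E^*\otimes L^{-1}\text{ is alternating and }\phi\gamma\phi=\lambda\phi\}.
\end{align*}
The maps $b\mapsto\phi b$ and $b\mapsto b-b^\T$ give exact sequences
\begin{gather}
0\to E^*\otimes N^{-1}\otimes L^{-1}\to\mathcal S\to\Kc_0\to0,\label{seq1}\\
0\to(\Sym^2E)^*\otimes L^{-1}\to\mathcal S\to\mathcal T\to0.\label{seq2}
\end{gather}

We claim that $\mathcal T\cong E\otimes N^{-1}$. In the frames of \eqref{normalform}, write
\[
\gamma=\begin{pmatrix}[w]&d\\-d^\T&\gamma_1\end{pmatrix}.
\]
Since $[x][w][x]=-(x^\T w)[x]$, the equation $\phi\gamma\phi=\lambda\phi$ is equivalent to
\[
\lambda=-x^\T w,\qquad [x]\,d=0,\qquad \gamma_1=(x^\T w)J.
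\]
The second condition means that $d=xz^\T$ for a unique column $z$ of length $2u-2$. Thus $\mathcal T$ is locally free with coordinates $(w,z)$, and $\lambda$ is determined by $\gamma$.

To a local section $v$ of $E\otimes N^{-1}$ associate the alternating form
\[
\gamma_v(e,e')=\phi^{[u-1]}\wedge v\wedge e\wedge e',
\]
which takes values in $L^{-1}$. Write $v=(v_0,v_1)$ according to the blocks. Viewing the blocks as $2$-vectors, we have $\phi^{[u-1]}=J^{[u-1]}+[x]\wedge J^{[u-2]}$. Expanding shows that $\gamma_v$ has
\[
w=v_0,\qquad d=x(Jv_1)^\T,\qquad \gamma_1=(x^\T v_0)J.
\]
Hence $v\mapsto\gamma_v$ is an isomorphism from $E\otimes N^{-1}$ onto $\mathcal T$, which proves the claim.

For $t\gg0$, the outer terms of \eqref{seq2} and the left term of \eqref{seq1} now have cohomology only in degree $n\ge5$. Therefore $H^2(\mathcal S)=0$ and $H^2(\Kc_0)=0$. Since $H^2(\Oc)=0$, the lemma follows.
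\end{proof}

\begin{Theorem}\label{pfaffian}
Let $t\gg0$, let $\phi$ be general, and set $X=X(\phi)$. Then:
\begin{enumerate}[{\rm (a)}]
\item $X$ is smooth and connected of dimension $n-3$;
\item $H^1(\Oc_X(1))=H^1(T_{\PP^n}|_X)=0$;
\item $\sigma(X)=\sigma(E)$.
\end{enumerate}
\end{Theorem}

\begin{proof}
(a), (b) Alternating matrices of size $2u+1$ and rank $2u-2$ have codimension $3$. Those of smaller rank have codimension $10>n$. By Lemma~\ref{bertini}, $\phi$ has rank at least $2u-2$ everywhere, and $X$ is empty or smooth of codimension three.

Tensor \eqref{BE} with $N^{-1}\otimes G$, where $G=\Oc$, $\Oc(1)$ or $T_{\PP^n}$. For $t\gg0$ the three left terms have cohomology only in degree $n\ge5$. It follows that $H^i(G|_X)\cong H^i(G)$ for $i=0,1$. This proves both parts.

(c) Consider the stack of triples $(E,L,\phi)$, where $L$ is a line bundle, $\phi$ has rank at least $2u-2$ everywhere, and the fibers of $X(\phi)$ have codimension three. Its morphism to $\Coh^n$ given by $E$ is smooth at our triple, because $H^2(\Oc)=0$ and $H^1(\bigwedge^2E\otimes L)=0$. We show that its morphism to $\Hilb^n$ is smooth as well.

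Let $(E_A,L_A,\phi_A)$ be a deformation, and let $X'$ be a flat lift of $X(\phi_A)$. We look for a lift $(E',L',\phi')$ with $X(\phi')=X'$. The automorphisms of such a lift form the sheaf $\fka\otimes\Kc$. By Lemmas~\ref{glue} and~\ref{stabilizer}, it suffices to show that such lifts exist locally and are locally isomorphic.

Locally put $\phi_A$ in the form \eqref{normalform}, and lift its three entries to generators $x'$ of $\Ic_{X'}$. Then $\phi^\circ=[x']\oplus J$ is a lift with $X(\phi^\circ)=X'$. After lifting the frames, any other lift has the form $\phi^\circ+\delta$, where $\delta$ is alternating with entries in $\fka\otimes\Oc$. An infinitesimal change of the frames, given by $(a,\lambda)$ with entries in $\fka\otimes\Oc$, adds
\[
a\phi+\phi a^\T-\lambda\phi
\]
to $\delta$. It does not change the Pfaffian ideal. We use such changes to remove $\delta$.

Let $a_0$, $a_{01}$ and $a_1$ be the upper left, upper right and lower right blocks of $a$, and let its remaining block be zero. The block $a_{01}$ adds $a_{01}J$ to the upper right block of $\delta$. The block $a_1$ adds $a_1J-(a_1J)^\T$ to the lower right block, and this is an arbitrary alternating matrix. So we may assume that $\delta=[y]\oplus0$.

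The Pfaffian ideal of $\phi^\circ+\delta$ is now generated by the entries of $x'+y$. It equals $\Ic_{X'}$, so by flatness of $X'$ the entries of $y$ lie in
\[
\Ic_{X'}\cap\fka\Oc=\fka\Ic_{X'}\cong\fka\otimes\Ic_X.
\]
Hence $y=a_0^\T x$ for a $3\times3$ matrix $a_0$ with entries in $\fka\otimes\Oc$. Take $\lambda=\tr a_0$ and $a_{01}=0$, and choose $a_1$ with $a_1J+Ja_1^\T=\lambda J$. The identity
\[
a_0[x]+[x]a_0^\T=[(\tr a_0)x-a_0^\T x]
\]
shows that this change adds $-[y]\oplus0$ to $\delta$. Thus every lift with Pfaffian scheme $X'$ is locally isomorphic to $\phi^\circ$.
\end{proof}

By \eqref{BE}, the canonical bundle of $X$ is the restriction of a line bundle on $\PP^n$. So the varieties in Theorem~\ref{pfaffian} are subcanonical of codimension three. Unlike the arithmetically Gorenstein ones, they will turn out to have arbitrary obstructions.

\section{Murphy's law}\label{section6}

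We use the following result of Vakil.

\begin{Theorem}[{\cite[Theorem 1.1, M2d]{V}}]\label{vakil}
Every singularity type of finite type over $\ZZ$ occurs on the Hilbert scheme of (not necessarily smooth) surfaces in $\PP^4$.
\end{Theorem}

\begin{Proposition}\label{allbundles}
Let $\sigma$ be a singularity type of finite type over $\ZZ$. There is an algebraically closed field $K$ such that, for each $n\ge4$ and all sufficiently large $r$, some vector bundle $E$ of rank $r$ on $\PP^n_K$ has $\sigma(E)=\sigma$.
\end{Proposition}

\begin{proof}
By Theorem~\ref{vakil}, there is a surface $Y\subset\PP^4_K$ with $\sigma(Y)=\sigma$, where $K$ is the algebraic closure of the residue field of the corresponding point. Lemma~\ref{ideal} and Corollary~\ref{bundles} give a vector bundle of type $\sigma$ and of rank at least $4$ on $\PP^4_K$. Theorem~\ref{determinantal} then gives a smooth surface $X\subset\PP^4_K$ with $\sigma(X)=\sigma$ and $H^1(\Oc_X(1))=0$.

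By Lemma~\ref{embed}(a), $X$ has type $\sigma$ also as a subscheme of $\PP^n_K$. Now apply Lemma~\ref{ideal} and Corollary~\ref{bundles} on $\PP^n_K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{second}{\rm (b)}]
Combine Propositions~\ref{allbundles} and~\ref{stable}. Slope stable vector bundles form an open substack of $\Coh^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix a singularity type $\sigma$. In case (i), apply Theorem~\ref{determinantal} to a bundle of type $\sigma$ and of large rank on $\PP^n_K$, given by Proposition~\ref{allbundles}.

In case (ii) we have $5\le k+3\le9$. Take a bundle of type $\sigma$ and of large odd rank on $\PP^{k+3}_K$. Theorem~\ref{pfaffian} gives a smooth connected $k$-fold of type $\sigma$ in $\PP^{k+3}_K$, and Lemma~\ref{embed}(a) allows us to pass to $\PP^n_K$.

In both cases $H^1(T_{\PP^n}|_X)=0$. The assertion on abstract deformations is Lemma~\ref{embed}(b).
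\end{proof}

We record two consequences. They apply in particular to smooth surfaces in $\PP^4$ and to smooth threefolds in $\PP^5$.

\begin{Corollary}\label{consequences}
Let $(k,n)$ be as in Theorem~\ref{main}, and let $e\ge1$.
\begin{enumerate}[{\rm (a)}]
\item For every prime $p$ there is a smooth connected $k$-fold $X\subset\PP^n$ over $\overline{\mathbb F}_p$ which lifts to the ring of Witt vectors of length $e$, but which has no flat lift, even as an abstract variety, to an Artinian local ring with residue field $\overline{\mathbb F}_p$ in which $p^e\ne0$. In particular, $X$ does not lift to characteristic zero.
\item The Hilbert scheme of smooth connected $k$-folds in $\PP^n_{\mathbb C}$ has an irreducible component of multiplicity exactly $e$.
\end{enumerate}
\end{Corollary}

\begin{proof}
(a) Apply Theorem~\ref{main} to the type of $\Spec\ZZ/p^e$. Being smooth over $\ZZ/p^e$ near a point depends only on the singularity type. Hence $\Hilb^n$ has a nonempty open subscheme $U$ which is smooth over $\ZZ/p^e$ and parametrizes smooth connected $k$-folds with $H^1(T_{\PP^n}|_X)=0$. Let $X$ be an $\overline{\mathbb F}_p$-point of $U$. It lifts to the Witt vectors of length $e$ by smoothness. By Lemma~\ref{embed}(b), any abstract lift over an Artinian local ring $A$ gives a morphism $\Spec A\to U$, so $p^e=0$ in $A$.

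(b) Apply Theorem~\ref{main} to the type of $\Spec\ZZ[x]/(x^e)$ at its generic point. Smooth morphisms preserve the characteristic and the multiplicity of irreducible components. Extension of the base field from $\mathbb Q$ to $\mathbb C$ also preserves multiplicities.
\end{proof}

The determinantal and Pfaffian constructions work because they accept vector bundles of arbitrarily large rank. The spinor tenfold in $\PP^{15}$, which also lies on the boundary $3k=2n$, does not come with such a construction. This leaves the following question open.

\begin{Question}
Does the Hilbert scheme of smooth tenfolds in $\PP^{15}$ satisfy Murphy's law? More generally, for $k\ge2$, does the law hold whenever $\PP^n_{\mathbb C}$ contains a smooth connected $k$-fold which is not a complete intersection?
\end{Question}

\end{document}
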